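\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{\textbf{Theorem}}[section]
\newtheorem{lemma}[thm]{\textbf{Lemma}}
\newtheorem{prop}[thm]{\textbf{Proposition}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{A KAM theorem for frozen planets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in the spatial Helium atom the frozen planet orbits are accumulated by a set of invariant tori of positive measure. The problem has no small parameter. The proof rests on a compactness theorem for rotating frozen planets, which connects these orbits to an integrable limit of Helium itself. As an application we obtain quantum states whose lifetime exceeds every power of the quantum number.
\end{abstract}

\section{Introduction}

The classical Helium atom is the Hamiltonian system
\begin{equation}\label{ham}
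H=\frac{|p_1|^2+|p_2|^2}{2}-\frac{2}{|q_1|}-\frac{2}{|q_2|}+\frac{1}{|q_1-q_2|},\qquad q_1,q_2\in\mathbb{R}^3.
\end{equation}
In simulations it usually ionizes. In 1990 Richter and Wintgen \cite{rw} found an unexpected exception, the frozen planet orbit. This is a collinear motion on one side of the nucleus, in which the inner electron keeps bouncing while the outer one hardly moves. Numerically it is surrounded by invariant tori, even if the electrons are allowed to leave the line. Quantizing these tori predicts long-lived states of Helium \cite{rbws,trr}. Tori with nonzero angular momentum were observed in \cite{yk}.

The mathematical literature has concentrated on the existence of the orbit. Consider a motion on a ray in which the electrons have distances $\rho<R$ from the nucleus. Following Frauenfelder \cite{f} we call it a \emph{symmetric frozen planet} if both electrons start at rest and the outer one is at rest again at the first time $T$ with $\rho(T)=0$. By reflection it has period $2T$. Frauenfelder proved compactness for such orbits along a homotopy to a mean interaction. Building on this, Cieliebak, Frauenfelder and Volkov showed that they exist and computed their algebraic count \cite{cfv1,cfv2}. Other existence proofs are due to Zhao \cite{z} and to Baranzini, Canneori and Terracini \cite{bct1}, who also treat $n$ electrons \cite{bct2}.

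In this paper we prove that the tori exist. For $E<0$ let $\Sigma_E$ be the hypersurface $H^{-1}(E)$ with the collisions of the inner electron regularized. Let $\mathcal{F}_E\subset\Sigma_E$ be the union of the symmetric frozen planets on all rays. We shall see that it consists of the rotations of a single orbit.

\begin{thm}\label{main}
For every $E<0$, every neighbourhood of $\mathcal{F}_E$ in $\Sigma_E$ contains a set of positive Liouville measure which is a union of five-dimensional invariant tori. On these tori the motion is quasiperiodic and free of collisions.
\end{thm}

In particular, with positive probability the atom stays close to a frozen planet forever and never ionizes. We know of no earlier proof that the bounded motions of Helium have positive measure.

The usual way to such a theorem is to compute a twist determinant. Here the orbit is not known explicitly, and neither the charge nor the masses may be varied. We use instead the angular momentum as a homotopy parameter. Write a planar motion as
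$$q_1=Re^{i\varphi},\qquad q_2=\rho e^{-i\chi},\qquad M=R^2\dot\varphi,\qquad m=\rho^2\dot\chi,\qquad \theta=\varphi+\chi.$$
A \emph{rotating frozen planet} is a solution of Hamilton's equations on some interval $[0,T]$ such that
\begin{equation}\label{modul}
\left\{\begin{array}{l}
0<\rho<R \text{ on } [0,T],\qquad 0<\theta<\pi \text{ on } (0,T),\\
\rho(0)=1,\quad \varphi(0)=\chi(0)=0,\quad \theta(T)=\pi,\\
\dot R(0)=\dot\rho(0)=\dot R(T)=\dot\rho(T)=0,\\
0<m(0)<M(0).
\end{array}\right.
\end{equation}
The electrons turn in opposite directions from conjunction to opposition, and the total angular momentum is $L=M-m$. Put $\psi=\varphi(T)$. By reflection, the state at time $2T$ is the initial state rotated by $2\psi$. The condition $\rho(0)=1$ only fixes the scaling $(q,t)\mapsto(aq,a^{3/2}t)$. We regard the moduli space $\mathcal{M}$ of solutions of (\ref{modul}) as a set of triples $(R(0),m(0),M(0))\in\mathbb{R}^3$.

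A family in $\mathcal{M}$ could break down in several ways. There could be a triple collision, the electrons could exchange their roles, or one of the last two inequalities in (\ref{modul}) could fail on an orbit which is not collinear. None of this happens.

\begin{thm}\label{path}
Every sequence in $\mathcal{M}$ with bounded $R(0)$ has a subsequence which converges in $\mathcal{M}$ or to the symmetric frozen planet. There is a real analytic path $c\colon\mathbb{R}\to\mathcal{M}$ such that $c(r)$ tends to the symmetric frozen planet as $r\to\infty$, while $R(0)\to\infty$ as $r\to-\infty$.
\end{thm}

As $r\to-\infty$ both electrons approach circular Kepler motions, and we can compute the Floquet exponents. Together with the constant function they are linearly independent along the path. Analytic continuation carries this property to the frozen planet, where it becomes R\"ussmann's nondegeneracy condition. The idea of verifying this condition from linear data by analytic continuation goes back to the proof of Arnold's planetary theorem by Herman and F\'ejoz \cite{fejoz}.

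Our tori have small but nonzero angular momentum. We make no claim about tori with $L=0$ or about Lyapunov stability. The application to the quantum atom is given in Appendix~\ref{quantum}.

\section{Proof of the main result}

We use the following standard facts about the regularization of binary collisions \cite{ss}. After a time change the flow is analytic. The state of the outer electron is an analytic function on the regularized space, and so are the position, angular momentum and Runge--Lenz vector of the inner one. Consequently the time-$t$ map between collision-free states is analytic, even if a collision occurs in between.

\subsection{Compactness}

In this subsection we relax the last line of (\ref{modul}) to
\begin{equation}\label{weak}
0\le m(0)\le M(0),\qquad M(0)>0,
\end{equation}
and fix a solution of the relaxed problem. We write $\langle\cdot,\cdot\rangle$ and $\times$ for the scalar product and the determinant in $\mathbb{C}=\mathbb{R}^2$, and abbreviate
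$$d=|q_1-q_2|,\qquad f=\frac{q_1-q_2}{d^3},\qquad X_j=\re q_j,\qquad D=X_1-X_2,$$
$$I(t)=\int_0^t\re f,\qquad \Delta=R(0)-1,\qquad \sigma=\frac{\rho}{R},\qquad \sigma_0=\sigma(0)=\frac1{1+\Delta}.$$
The equations of motion are $\ddot q_1=-2q_1/R^3+f$ and $\ddot q_2=-2q_2/\rho^3-f$. They give
$$\dot M=\dot m=N:=q_1\times f=\frac{R\rho\sin\theta}{d^3}\ge0.$$
Hence $0<m\le M$ on $(0,T]$ and $m/M$ is nondecreasing. The angles $\varphi$ and $\chi$ increase strictly to $\psi$ and $\pi-\psi$. Since $\chi(t)\le m(t)\int_0^t\rho^{-2}$, we have $\chi/m\to0$ as $t\to0$, even if $m(0)=0$.

\begin{lemma}\label{D}
We have $\dot D\ge2I\ge0$. In particular, $D\ge\Delta$ and $\psi<\pi/2$.
\end{lemma}
\textbf{Proof: } Note that $\ddot D=2\dot I+2h$, where $h=\cos\chi/\rho^2-\cos\varphi/R^2$. Where $\chi\le\varphi$ we have $\chi\le\pi/2$, and so $h\ge0$. On a component of $\{\chi>\varphi\}$ with left endpoint $a$ we have $\varphi<\pi/2$, and $u=\sin\chi-\sin\varphi$ is nonnegative and vanishes at $a$. For $t$ in this component
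$$\int_a^th=\int_a^t\Big(\frac{\dot\chi\cos\chi}{m}-\frac{\dot\varphi\cos\varphi}{M}\Big)\ge\int_a^t\frac{\dot u}{m}=\frac{u(t)}{m(t)}+\int_a^t\frac{uN}{m^2}\ge0.$$
Thus $\dot D\ge2I$ on $[0,T]$. Since $\dot I=D/d^3$ and $D(0)=\Delta>0$, both $D$ and $I$ increase. Finally $D(T)=(R+\rho)\cos\psi$. \hfill$\square$

\medskip
For a Kepler orbit the velocity runs along a circle, Hamilton's hodograph. We follow the centres of the osculating hodographs,
$$K_1=\dot q_1-\frac{2ie^{i\varphi}}{M},\qquad K_2=\dot q_2+\frac{2ie^{-i\chi}}{m}.$$
They satisfy $\dot K_1=f+2ie^{i\varphi}N/M^2$ and $\dot K_2=-f-2ie^{-i\chi}N/m^2$. Put
$$k_1=\re K_1,\quad k_2=-\re K_2,\quad l_1=-\langle K_1,e^{i\psi}\rangle,\quad l_2=\langle K_2,e^{i\psi}\rangle.$$
The boundary conditions say that $k_j(0)=l_j(T)=0$. Hence
\begin{align}
k_2(t)&=I(t)+\int_0^t\frac{2N\sin\chi}{m^2},\label{k2}\\
l_1(t)&=\int_t^T\Big(\langle f,e^{i\psi}\rangle+\frac{2N\sin(\psi-\varphi)}{M^2}\Big),\nonumber\\
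l_2(t)&=\int_t^T\Big(\langle f,e^{i\psi}\rangle+\frac{2N\sin(\psi+\chi)}{m^2}\Big).\nonumber
\end{align}
Since $0\le\psi-\varphi\le\psi+\chi\le\pi$ and $\psi<\pi/2$, we have $\langle f,e^{i\psi}\rangle>0$. So $k_2>0$ for $t>0$, and $l_1,l_2>0$ for $t<T$.

\begin{lemma}\label{mono}
The radius $\rho$ is strictly decreasing, $R-\rho\ge\Delta$, and $\sigma\le\sigma_0$. Moreover, $L>0$, $m(0)^2<2$ and $M(0)^2<2R(0)$.
\end{lemma}
\textbf{Proof: } We have $\dot R=\langle K_1,e^{i\varphi}\rangle$ and $\dot\rho=\langle K_2,e^{-i\chi}\rangle$. Expanding the unit vectors in the basis $1,e^{i\psi}$ gives
$$\dot R\sin\psi=k_1\sin(\psi-\varphi)-l_1\sin\varphi,\qquad -\dot\rho\sin\psi=k_2\sin(\psi+\chi)+l_2\sin\chi.$$
The second formula shows that $\dot\rho<0$ on $(0,T)$. Next we claim
\begin{equation}\label{sines}
\sin(\psi+\chi)\ge\frac mM\sin(\psi-\varphi).
\end{equation}
This is clear if $\psi+\chi\le\pi/2$. Otherwise it follows from the concavity of the sine and
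$$\pi-\psi-\chi(t)=\int_t^T\frac m{\rho^2}\ge\frac{m(t)}{M(t)}\int_t^T\frac M{R^2}=\frac{m(t)}{M(t)}\big(\psi-\varphi(t)\big).$$
By (\ref{sines}) we have $l_2\ge l_1$. Furthermore $Mk_1+mk_2\ge0$, because this function vanishes at $0$ and has derivative $N\dot D+(M+m)\dot I\ge0$. At times when $\chi\ge\varphi$, and hence $\sin\chi\ge\sin\varphi$, we conclude
$$(\dot R-\dot\rho)\sin\psi\ge\frac{Mk_1+mk_2}{M}\sin(\psi-\varphi)+(l_2-l_1)\sin\varphi\ge0.$$
At times when $\chi\le\varphi$ we have $(R-\rho)\cos\varphi\ge D\ge\Delta$. Together this gives $R-\rho\ge\Delta$ on $[0,T]$, and so $\sigma\le\rho/(\rho+\Delta)\le\sigma_0$.

The remaining claims follow from $l_2(0)\ge l_1(0)>0$ and
$$l_1(0)=\Big(\frac2{M(0)}-\frac{M(0)}{R(0)}\Big)\sin\psi,\qquad l_2(0)=\Big(\frac2{m(0)}-m(0)\Big)\sin\psi,$$
where the second formula is only needed if $m(0)>0$. \hfill$\square$

\medskip
Let $t_1\in(0,T)$ be the time at which $\chi=\pi/2$. Put $m_1=m(t_1)$ and $\rho_1=\rho(t_1)$.

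\begin{lemma}\label{bounds}
The energy is negative, $\sigma_0<\frac45$, $T\le\pi/\sqrt2$, and $m(T)\le\frac76m_1$.
\end{lemma}
\textbf{Proof: } The derivative of $R^2+\rho^2$ vanishes at both ends, so the virial identity gives
\begin{equation}\label{virial}
\int_0^T\big(|\dot q_1|^2+|\dot q_2|^2\big)=-2HT.
\end{equation}
Hence $H<0$. At $t=0$ this implies $1/\Delta<2+2/(1+\Delta)$, so that $\Delta>\frac14$.

On $[0,t_1]$ we have $\ddot X_2\le-2X_2$, whence $t_1\le\pi/\sqrt8$ by Sturm comparison. The inequality $k_2(t_1)>0$ reads $m_1^2>2\rho_1$. Therefore $T-t_1\le\frac\pi2\rho_1^2/m_1\le\pi/\sqrt8$.

On $[t_1,T]$ we have $d^2\ge R^2+\rho^2$ and $\sin\theta\le\sin\chi$. Thus
$$N\rho^2\le\frac{\rho\,\sigma^2\sin\chi}{(1+\sigma^2)^{3/2}}\le2^{-3/2}\rho_1\sin\chi.$$
Since $m^2$ has derivative $2N\rho^2\dot\chi$, we get $m(T)^2\le(1+2^{-3/2})m_1^2\le\frac{49}{36}m_1^2$. \hfill$\square$

\medskip
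The most delicate point is that the inner electron cannot start at rest.

\begin{prop}\label{rest}
We have $m(0)>0$. Hence every solution of the relaxed problem belongs to $\mathcal{M}$.
\end{prop}
\textbf{Proof: } Assume that $m(0)=0$, so that $L=M(0)$. Let $\delta$ be the argument of $q_1-q_2$. Since $D>0$ and $N\ge0$, we have $\varphi\le\delta<\pi/2$. Put
$$P=\dot q_1+\dot q_2,\qquad J(t)=\int_0^t\frac{2e^{i\varphi}}{R^2},\qquad j=\re J(T),\qquad b=\sigma_0(1-\sigma_0)L.$$

\noindent\textbf{Step 1: } \emph{We have $\sin\delta\le(1-\sigma_0)LI$ and $N\le bX_1I/D^2$.}

\medskip
The relative angular momentum $\lambda=d^2\dot\delta$ satisfies
$$\dot\lambda=-2R\rho\sin\theta\,(\rho^{-3}-R^{-3})\le0,\qquad \lambda(0)=(1-\sigma_0)L.$$
The derivative of $\sin\delta$ is $\lambda\dot I$, which proves the first inequality. From $X_2\le1$ and $D\ge\Delta$ we get $D\ge(1-\sigma_0)X_1$. Hence
$$\frac d{dt}(\tan\delta-\tan\varphi)=\frac\lambda{D^2}-\frac M{X_1^2}\le\frac b{D^2}=\frac{b\,\dot I}{\cos^3\delta}.$$
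Given $t$, let $t'\le t$ be the first time with $\delta(t')=\delta(t)$. On $[0,t']$ we have $\cos\delta\ge\cos\delta(t)$. Integrating over this interval, and using that $\varphi$ and $I$ increase, we obtain $(\tan\delta-\tan\varphi)\cos^3\delta\le bI$ at time $t$. The left-hand side equals $ND^2/X_1$.

\medskip\noindent
\textbf{Step 2: } \emph{We have $m(T)<L$ and $-\int_0^TN\re P<Lj$.}

\medskip
Note that $\dot X_1=I-\re J\ge I-j$. Since $\dot X_1(T)<0$, we have $I<j$. By (\ref{k2}) we also have $-\dot X_2\ge k_2\ge I$.

On $[0,t_1]$ put $x=X_2/X_1\ge0$ and $W=\dot X_1X_2-X_1\dot X_2$. By Lemma~\ref{D}
$$W=\dot DX_2-D\dot X_2\ge(2X_2+D)I=(1+x)X_1I.$$
Step 1 therefore gives $(1+x)N\le bW/D^2$, and
$$-N\re P=\frac{NW}{X_1}-(1+x)N\dot X_1\le\frac{bW}{D^2}\big(I+(j-I)\big)=\frac{bjW}{D^2}.$$
Now $W/D^2$ is the derivative of $-X_2/D$, so its integral over $[0,t_1]$ is $1/\Delta=\sigma_0/(1-\sigma_0)$. We obtain
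$$m_1\le\sigma_0^2L,\qquad -\int_0^{t_1}N\re P\le\sigma_0^2Lj.$$
By Lemma~\ref{bounds} the first inequality implies $m(T)<L$.

On $[t_1,T]$ we have $-\dot X_2\le\rho\dot\chi\sin\chi$. Since $d\ge R$ there,
$$N\rho=\frac{R\rho\sin(\delta-\varphi)}{d^2}\le\sigma_0\sin\delta\le bj.$$
Hence $-\int_{t_1}^TN\dot X_2\le bj$. Finally $-\int_{t_1}^TN\dot X_1\le j(m(T)-m_1)\le\frac16\sigma_0^2Lj$. The three bounds add up to $(\sigma_0+\frac16\sigma_0^2)Lj$, which is less than $Lj$ because $\sigma_0<\frac45$.

\medskip\noindent
\textbf{Step 3: } \emph{We derive a contradiction.}

\medskip
The vector $Z=mP+2ie^{-i\chi}-2ie^{i\varphi}$ satisfies $Z(0)=0$ and $\dot Z=NP+L\dot J$. By Step 2 we have $\re Z(T)>0$. The equations of motion give $\im P\ge-\im J(T)$, so that
$$\im Z(T)\ge\big(L-m(T)\big)\im J(T)\ge0.$$
But the boundary conditions make $Z(T)$ orthogonal to $e^{i\psi}$, and $0<\psi<\pi/2$. \hfill$\square$

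\begin{prop}\label{compact}
Every sequence in $\mathcal{M}$ with bounded $R(0)$ has a subsequence which converges in $\mathcal{M}$ or to a symmetric frozen planet. In the second case $T$ tends to the collision time and $\psi\to0$.
\end{prop}
\textbf{Proof: } By Lemmas~\ref{mono} and~\ref{bounds} we may assume that the initial data and the times $T$ converge, and we have $d\ge R-\rho>\frac14$ throughout. The times $T$ are bounded away from zero, since the inner electron starts at $1$ with bounded speed.

Suppose that the limit of $M(0)$ is positive. Then $m(t_0)$ is bounded away from zero for every small $t_0>0$. Negativity of the energy gives $m^2/(2\rho^2)-2/\rho<8$, so $\rho$ is bounded away from zero as well. The limit solves the relaxed problem and lies in $\mathcal{M}$ by Proposition~\ref{rest}.

Otherwise the solutions converge, after regularization, to a collinear solution starting at rest. Let $T_c$ be its first collision time. The limit of $T$ is at least $T_c$, because $\theta\to0$ uniformly on compact subsets of $[0,T_c)$. It is at most $T_c$, because $\rho$ decreases on $[0,T]$. The outer electron converges in $C^1$, so that $\dot R(T_c)=0$ and $\psi\to0$. \hfill$\square$

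\subsection{The collinear end}

We now fix a symmetric frozen planet with $\rho(0)=1$. It has a radial frequency and a bending frequency. We have to show that both are real and that they are different, since equal frequencies could become complex when the atom starts to rotate.

Put $V=-\dot\rho$, $y=1/(1-\sigma)$ and $y_0=y(0)$. Introduce the time $s\in[0,S]$ by $ds=dt/R^2$. A bar denotes the mean value with respect to $s$, and $Y=\overline{y^3}$.

\begin{lemma}\label{coll}
The function $\sigma$ decreases and $R$ increases. Moreover,
$$\overline{y^2}=2,\qquad Y\ge2^{3/2},\qquad y_0<1.68,\qquad \sigma_0<\tfrac{17}{42},\qquad T^2\sigma_0^3<0.041.$$
\end{lemma}
\textbf{Proof: } The equations of motion give
$$\frac{d\dot R}{ds}=y^2-2,\qquad \frac{d^2\sigma}{ds^2}=-R\kappa(\sigma),\qquad \kappa(\sigma)=\frac2{\sigma^2}-2\sigma+\frac{1+\sigma}{(1-\sigma)^2}>0.$$
Hence $\sigma$ is decreasing and concave in $s$. Then $\dot R$ is concave in $s$ and vanishes at both ends. So $\dot R\ge0$ and $\overline{y^2}=2$, and Jensen's inequality gives $Y\ge2^{3/2}$.

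By concavity $\sigma\ge\sigma_0(1-s/S)$, which implies $2=\overline{y^2}\ge y_0$. Thus $\sigma\le\frac12$, and in this range $\kappa'=-4\sigma^{-3}-2+(3+\sigma)y^3<0$. Therefore $R\kappa(\sigma)$ increases with $s$, which improves the lower bound to $\sigma\ge\sigma_0(1-s^2/S^2)$. It follows that
$$2\ge\int_0^1\frac{d\tau}{(1-\sigma_0+\sigma_0\tau^2)^2}=\frac{y_0}2\Big(1+\frac{y_0\arctan\sqrt{y_0-1}}{\sqrt{y_0-1}}\Big).$$
The right-hand side increases with $y_0$ and exceeds $2.01$ at $y_0=1.68$, that is, at $\sigma_0=\frac{17}{42}$. Finally $\dot V\ge2/\rho^2$ gives $V^2\ge4(1/\rho-1)$, and so $T\le\pi/4$. \hfill$\square$

\medskip
We compare both frequencies with the number $\Theta=\overline R\,S^2(Y-2)$. Since $\overline RS\le\sigma_0T$, $S\le\sigma_0^2T$ and $Y-2\le2(y_0-1)$, we have $0<\Theta<0.056$.

\begin{lemma}\label{radial}
The nontrivial Floquet multipliers for collinear variations are $e^{\pm i\gamma_{\rm r}}$, where $0<\gamma_{\rm r}<\pi$ and $(\gamma_{\rm r}/2)^2\ge1.24\,\Theta$. There is at most one symmetric frozen planet with $\rho(0)=1$.
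\end{lemma}
\textbf{Proof: } Put $p=\dot R/V=\tan\vartheta$. Since $R+\rho$ is strictly concave, $0\le p<1$. The function $p$ is smooth and even at $t=0$. At the collision $p=O((T-t)^{4/3})$ and $\dot p=O((T-t)^{1/3})$.

Let $w=\cos\vartheta\,\delta R+\sin\vartheta\,\delta\rho$ be the normal component of a variation which preserves the energy. It satisfies the classical equation of normal variation $\ddot w+Qw=0$. Here $Q$ is the second normal derivative of the potential plus $3\dot\vartheta^2$, so
$$Q=\frac{2(\cos\vartheta-\sin\vartheta)^2}{d^3}-\frac{4\cos^2\vartheta}{R^3}-\frac{4\sin^2\vartheta}{\rho^3}+3\dot\vartheta^2.$$
This extends to a continuous even function of period $2T$. If $\delta T$ is the variation of the collision time, then $\delta\rho=-\dot\rho\,\delta T+O(|T-t|^{4/3})$, and this expansion may be differentiated. So from both sides $(w,\dot w)$ tends to the variation of $(R,\dot R)$ at the moment of collision. Hence the equation holds through the collision and describes the linearized return map.

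\medskip\noindent
\textbf{Step 1: } \emph{We have $T\int_0^TQ\ge1.24\,\Theta$.}

\medskip
For $u=\sin\vartheta$ we have $\frac d{dt}(u^2\dot\rho/\rho)\le\dot u^2+u^2\ddot\rho/\rho\le\dot\vartheta^2-2u^2/\rho^3$. The boundary terms vanish, so $\int4\sin^2\vartheta/\rho^3\le2\int\dot\vartheta^2$. Differentiating the equations of motion gives
\begin{equation}\label{slope}
\frac d{dt}(V^2\dot p)=-V^2\Gamma,\qquad \Gamma=4p\Big(\frac1{\rho^3}-\frac1{R^3}\Big)+\frac{2(1-p^2)}{d^3}>0.
\end{equation}
Hence $p$ decreases, and
\begin{equation}\label{p0}
p\le p(0)=\frac{y_0^2-2}{2\sigma_0^{-2}+y_0^2}<\min\big\{0.055,\tfrac12\sigma_0^2\big\}.
\end{equation}
We use $(\cos\vartheta-\sin\vartheta)^2\ge1-2p$ and Chebyshev's inequality for the decreasing functions $y^3$ and $1/R$. With $T=S\,\overline{R^2}$ this yields
$$T\int_0^TQ\ge T\int_0^S\frac{1.78\,y^3-4}{R}\,ds\ge S^2\,\overline{R^2}\;\overline{R^{-1}}\,(1.78\,Y-4).$$
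Step 1 follows, since $\overline{R^2}\;\overline{R^{-1}}\ge\overline R$, and $1.78\,Y-4\ge1.24\,(Y-2)$ for $Y\ge2^{3/2}$.

\medskip\noindent
\textbf{Step 2: } \emph{The positive part of $Q$ satisfies $T\int_0^TQ_+<1$.}

\medskip
Since $-\ddot R\le\sigma_0^2$ and $V$ increases, $\dot R\le\sigma_0^2(T-t)\le\sigma_0^2\rho/V$. Hence $p\le\sigma_0^2\rho^2/(4-4\rho)$. Using this for $\rho\le\frac34$ and (\ref{p0}) otherwise, we get $p\le\sigma_0^2\rho^2$. Moreover $d^{-3}\le(\sigma_0y_0)^3\le4.75\,\sigma_0^3$. By (\ref{slope}) we have $\ddot p\ge-\Gamma$, so that
$$\int_0^T\dot p^2=-\int_0^Tp\ddot p\le\int_0^T\Big(\frac{4p^2}{\rho^3}+\frac{2p}{d^3}\Big)\le2.15\,\sigma_0^3T.$$
Since $Q\le2/d^3+3\dot p^2$, we obtain $T\int_0^TQ_+\le16\,T^2\sigma_0^3<1$.

\medskip\noindent
\textbf{Step 3: } \emph{We prove the lemma.}

\medskip
We argue as in Lyapunov's stability criterion. Let $\mu(\gamma)$ be the lowest eigenvalue of $-d^2/dt^2-Q$ under the condition $w(t+2T)=e^{i\gamma}w(t)$. The test function $e^{i\gamma t/2T}$ and Step 1 give
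$$T^2\mu(\gamma)\le(\gamma/2)^2-1.24\,\Theta.$$
A real antiperiodic function has a zero, so that $\max w^2\le\frac T2\int_0^{2T}\dot w^2$. By Step 2 this implies $\mu(\pi)>0$. Hence $\mu$ has a zero $\gamma_{\rm r}\in(0,\pi)$, and it satisfies the claimed bound.

For uniqueness, release the electrons from rest at $\rho=1$ and $R=R_0>1$. Since $d$ is convex, a binary collision occurs at some time $T$. Consider $\dot R(T)$ as a function of $R_0$. At a zero of this function let $w_1,w_2$ solve $\ddot w+Qw=0$ with initial data $(1,0)$ and $(0,1)$. Since $Q$ is even, $\dot w_1(T)w_2(T)=-\sin^2(\gamma_{\rm r}/2)$. By Step 2 the solution $w_2$ has no zero in $(0,T]$, so $\dot w_1(T)<0$. The variation $w_1$ keeps the electrons initially at rest, and it increases $R(0)/\rho(0)$ because $p(0)<\sigma_0$. So our function has negative derivative at each zero, and has at most one zero. \hfill$\square$

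\begin{lemma}\label{bend}
In each direction transverse to the ray the multipliers are $1,1,e^{\pm i\gamma_{\rm b}}$, where $0<\gamma_{\rm b}<\gamma_{\rm r}$.
\end{lemma}
\textbf{Proof: } Rotation and angular momentum account for two multipliers $1$. The other two belong to the linearized equations at $L=0$,
$$\dot\theta=\dot g\,m,\qquad \dot m=a\theta,\qquad\text{where}\quad a=\frac{R\rho}{d^3},\quad g=-\frac{\dot R+\dot\rho}2.$$
Note that $\dot g=R^{-2}+\rho^{-2}$ and $0\le g\le V/2$. The variable $\alpha=\theta-gm$ is the linearization of $\frac12\langle m\dot q_1+mK_2,e^{i\varphi}\rangle$. Since $mK_2$ is the Runge--Lenz vector turned by a right angle, $(\alpha,m)$ is continuous through the collision. We have
$$\dot\alpha=-ag(\alpha+gm),\qquad \dot m=a(\alpha+gm).$$
The coefficients are bounded, and the system is reversible under $m\mapsto-m$. Let $(\alpha_j,m_j)$, $j=1,2$, be the solutions with initial data $(1,0)$ and $(0,1)$. By reversibility, half the trace of the monodromy is $1+2\alpha_2(T)m_1(T)$. Put
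$$A=\int_0^Ta,\qquad B=\int_0^Tag^2,\qquad C=\int_0^Tag.$$
For both solutions $\theta$ and $m$ are positive on $(0,T)$, so $\alpha$ decreases. Hence $\dot m_1\le a+agm_1$, $\dot m_2\le agm_2$ and $-\dot\alpha_2\le ag^2m_2$. Gronwall's lemma gives
$$0<-\alpha_2(T)m_1(T)\le ABe^{2C}.$$

We estimate the three integrals. We have $a\,dt=R\sigma y^3ds$ and $\sigma y^3=y^3-y^2$. So Chebyshev's inequality gives $A\le\overline RS(Y-2)$. From $V\le-R\dot\sigma$ we get
$$2C\le\int_0^{\sigma_0}\frac{\sigma\,d\sigma}{(1-\sigma)^3}=\frac{(y_0-1)^2}2,\qquad\text{so that}\quad e^{2C}<1.261.$$
Integrating $2g\dot g\le(1+\sigma_0^2)V/\rho^2$ gives $\rho g^2\le(1+\sigma_0^2)(1-\rho)$. Since $\rho\ge\sigma/\sigma_0$,
$$B\le(1+\sigma_0^2)\int_0^S\Big(1-\frac\sigma{\sigma_0}\Big)y^3ds=(1+\sigma_0^2)\Big(2-\frac{Y-2}{y_0-1}\Big)S<0.911\,S.$$
Altogether $ABe^{2C}<1.15\,\Theta<1$. So the multipliers are $e^{\pm i\gamma_{\rm b}}$ with $0<\sin^2(\gamma_{\rm b}/2)<1.15\,\Theta$. Since $\Theta<0.056$,
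$$(\gamma_{\rm b}/2)^2\le\tan^2(\gamma_{\rm b}/2)<\frac{1.15\,\Theta}{1-1.15\,\Theta}<1.23\,\Theta.$$
Comparison with Lemma~\ref{radial} finishes the proof. \hfill$\square$

\subsection{The integrable end}

Let $\mathcal{U}\subset\mathbb{R}^3$ be the set of initial data satisfying all of (\ref{modul}), except possibly the two conditions $\dot R(T)=\dot\rho(T)=0$. Since $\dot\theta>0$, the set $\mathcal{U}$ is open and $T$ is an analytic function on it. Thus $\mathcal{M}$ is the zero set of the analytic map $F=(\dot R(T),\dot\rho(T))$.

\begin{lemma}\label{arc}
For large $R_*$ the set $\mathcal{M}\cap\{R(0)\ge R_*\}$ is a single analytic arc, parametrized by $R(0)\in[R_*,\infty)$, along which $F$ is a submersion. On this arc $M(0)^2=R(0)+O(1)$ and $m(0)^2\to2$.
\end{lemma}
\textbf{Proof: } Put $\eta=R(0)^{-1/2}$ and $\mu=\eta M(0)$. Consider first elements of $\mathcal{M}$ with $\eta\to0$. By Lemmas~\ref{mono} and~\ref{bounds} the quantities $f$, $N$ and $\ddot R$ are $O(\eta^4)$, and $T$ is bounded above and away from zero. More precisely, $\eta^{-4}\ddot R=\mu^2-1+O(\eta^2)$. Since $\ddot R$ has a zero, $\mu^2=1+O(\eta^2)$. Hence $\psi\sim T\eta^3$. Integrating the derivative of $mK_2$ gives, everywhere on $\mathcal{U}$,
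\begin{equation}\label{lenz}
-m(T)\dot\rho(T)=\big(2-m(0)^2\big)\sin\psi+\int_0^T\langle N\dot q_2-mf,e^{i\psi}\rangle.
\end{equation}
On $\mathcal{M}$ the integral is $O(\eta^4)$ by (\ref{virial}). Therefore $m(0)^2=2+O(\eta)$.

It remains to solve $F=0$ near $(\eta,\mu,m(0))=(0,1,\sqrt2)$. Substitute
$$R=\eta^{-2}+\eta^4\hat R,\qquad M=\mu/\eta+\eta^4\hat M,\qquad \varphi=\eta^3\hat\varphi.$$
The equations become analytic at $\eta=0$. There $\ddot{\hat R}=\mu^2-1$, $\dot{\hat\varphi}=\mu$, and $q_2$ solves the Kepler problem. By (\ref{lenz}) the map $\big(\eta^{-4}\dot R(T),\,m(T)\dot\rho(T)/\sin\psi\big)$ extends analytically to $\eta=0$, with value $\big((\mu^2-1)T,\,m(0)^2-2\big)$. The implicit function theorem now proves the lemma. \hfill$\square$

\medskip\noindent
\textbf{Proof of Theorem~\ref{path}: } The first assertion is Proposition~\ref{compact}. For the second we argue as in analytic bifurcation theory \cite{bt}. Extend $F$ holomorphically to a conjugation invariant open set whose intersection with $\mathbb{R}^3$ is $\mathcal{U}$. The arc of Lemma~\ref{arc} lies in a unique irreducible component of the zero set. This component is a conjugation invariant complex curve. Its normalization is a Riemann surface which maps onto it properly, and bijectively over the smooth points.

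Conjugation lifts to an antiholomorphic involution of the normalization. Its fixed point set is a properly embedded real analytic curve which maps to $\mathcal{M}$. The component containing the arc is noncompact. It therefore gives a proper analytic map $c\colon\mathbb{R}\to\mathcal{M}$ which runs along the arc as $r\to-\infty$. The arc is traversed only once, so $R(0)\le R_*$ for large $r$. By properness, Proposition~\ref{compact} and the uniqueness in Lemma~\ref{radial}, $c(r)$ tends to the symmetric frozen planet as $r\to\infty$. \hfill$\square$

\medskip
We return to three dimensions and divide out the rotations. Suppose that the total angular momentum $\Pi$, of length $L$, is not parallel to $q_1$. A unique rotation achieves $q_1=Re_x$ and $\Pi_y=0<\Pi_z$. Let $(q,p)$ be the state of the inner electron in this frame, and put $\ell=q\times p$ and $P=\dot R$. Then $\Pi_x=\ell_x$, and the outer electron has angular momentum $\Pi-\ell$. Hence (\ref{ham}) becomes
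$$H_L=\frac{P^2}2+\frac{\ell_y^2+\big(\sqrt{L^2-\ell_x^2}-\ell_z\big)^2}{2R^2}-\frac2R+\frac{|p|^2}2-\frac2{|q|}+\frac1{|Re_x-q|}.$$
For fixed $L$ the vector $\Pi$ varies only along a curve, so the reduced symplectic form is $dP\wedge dR+dp\wedge dq$. A rotating frozen planet is an orbit of $H_L$ of period $2T$. We denote the eigenvalues of its linearized return map at fixed energy by $e^{\pm i\gamma_j}$, $j=1,2,3$.

\begin{lemma}\label{asym}
Put $\varepsilon=1/L$. Along the arc of Lemma~\ref{arc} the exponents can be chosen such that, as $\varepsilon\to0$,
$$\gamma_1\sim\sqrt2\,\pi\,\varepsilon^3,\qquad \gamma_2-\gamma_1\sim\frac{9\sqrt2\,\pi}{16}\,\varepsilon^5,\qquad \gamma_3-\gamma_2\sim\frac{3\pi}2\,\varepsilon^6.$$
In particular, the functions $1,\gamma_1,\gamma_2,\gamma_3$ are linearly independent.
\end{lemma}
\textbf{Proof: } For the inner electron we use Poincar\'e's analytic symplectic coordinates $(n,\lambda,\zeta)$, $\zeta\in\mathbb{R}^4$, near the retrograde circular orbit. Here $\lambda$ is the mean longitude, the Kepler energy is $-2/n^2$, and $-\ell_z=n-|\zeta|^2/2$. Let $k$ be the vector pointing to the apocentre with $|k|^2+|\ell|^2=n^2$. Up to order and signs, the conjugate pairs $(\zeta_1,\zeta_2)$ and $(\zeta_3,\zeta_4)$ agree to first order with $(k_x,k_y)/\sqrt n$ and $(\ell_x,\ell_y)/\sqrt n$. For the outer electron we make the symplectic substitution $R=L^2(1+\varepsilon^{1/2}u)$, $P=\varepsilon^{3/2}v$.

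Along the arc $n\to\sqrt2$ and $z=(u,v,\zeta)\to0$. On a fixed complex neighbourhood of the limit circle
\begin{equation}\label{lead}
H_L=-\frac{\varepsilon^2}2-\frac2{n^2}+\varepsilon^3\Big(n+\frac{u^2+v^2-|\zeta|^2}2\Big)+O(\varepsilon^{7/2}).
\end{equation}

\noindent\textbf{Step 1: } \emph{We average over $\lambda$.}

\medskip
The part of $H_L$ which depends on $\lambda$ is $O(\varepsilon^4)$. One averaging step, with a generating function of this size, leaves a remainder $O(\varepsilon^3\cdot\varepsilon^4)$. We expand the interaction up to the quadrupole term and insert the first and second moments of a Kepler ellipse. This gives $H_L=\overline H+O(\varepsilon^7)$, where
\begin{align*}
\overline H&=-\frac2{n^2}+\frac{P^2}2-\frac1R+\frac{G_1}{R^2}+\frac{G_2}{R^3},\\
G_1&=\tfrac12\ell_y^2+\tfrac12\big(\sqrt{L^2-\ell_x^2}-\ell_z\big)^2+\beta k_x,\qquad \beta=\tfrac34n,\\
G_2&=\tfrac{n^2}{16}\big(n^2-6|k|^2+15k_x^2-3\ell_x^2\big).
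\end{align*}
At the energy of our orbit, the return maps of $H_L$ and $\overline H$ to $\{\lambda=0\}$ differ by $O(\varepsilon^7)$ in $C^2$. By (\ref{lead}) each has the form $\mathrm{id}+\varepsilon^3\Xi$, with $\Xi$ close to a fixed invertible linear map. So each has a unique fixed point near $z=0$. The two fixed points differ by $O(\varepsilon^4)$, and the linearizations there differ by $O(\varepsilon^7)$.

For $\overline H$ the variable $n$ is conserved, and the fixed point is a critical point of $\overline H(n,\cdot)$. The linearized return map is $\exp(T_*X)$, where $X$ is the linearized vector field in $z$ and $T_*\to\sqrt2\,\pi$.

\medskip\noindent
\textbf{Step 2: } \emph{We compute the frequencies without $G_2$.}

\medskip
In this case $G_1$ is conserved. It is the classical form of the dipole invariant of Gailitis and Damburg \cite{gd}. Its flow is
$$\dot\ell=\nabla_\ell G_1\times\ell+\beta e_x\times k,\qquad \dot k=\nabla_\ell G_1\times k+\beta e_x\times\ell.$$
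The critical point is $\ell=-me_z$, $k=\kappa e_x$, where $M\kappa=\beta m$ and $M=L+m$. In particular $\kappa=O(\varepsilon)$. The linearized equations split into
\begin{align*}
\delta\dot m&=-\beta k_y,&\dot k_y&=\big(Mm/\kappa+\beta-\kappa\big)\delta m,\\
\dot\ell_x&=L\ell_y,&\dot\ell_y&=-\big(M^2/L+\beta\kappa/m\big)\ell_x,
\end{align*}
where we used $k\cdot\ell=0$ to eliminate $k_z$. Both systems have the squared frequency $M^2+\beta^2-\beta\kappa$. The critical radius is $R=2G_1=M^2+2\beta\kappa$. Thus $X$ consists of three $2\times2$ blocks, with frequencies
$$\omega_1=\frac{\sqrt{M^2+2\beta\kappa}}{R^2},\qquad \omega_2=\omega_3=\frac{\sqrt{M^2+\beta^2-\beta\kappa}}{R^2}.$$
We have $\omega_1\sim\varepsilon^3$ and $\omega_2-\omega_1\sim\frac12\beta^2\varepsilon^5\sim\frac9{16}\varepsilon^5$.

\medskip\noindent
\textbf{Step 3: } \emph{We put $G_2$ back.}

\medskip
At the point of Step 2 the $z$-gradient of $G_2/R^3$ is $O(\varepsilon^{13/2})$. So the critical point moves by $O(\varepsilon^{7/2})$. Up to an error $O(\varepsilon^{13/2})$, the Hessian changes by $\varepsilon^6$ times the Hessian of $G_2$ at $\zeta=0$. The latter is block diagonal, and its two blocks have traces $\frac38n^3$ and $-\frac38n^3$. By (\ref{lead}) they are added to blocks of the form $-\varepsilon^3(\mathrm{id}+o(1))$. Hence $X$ differs by $O(\varepsilon^{13/2})$ from a block diagonal matrix with frequencies
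$$\omega_1,\qquad \omega_2-\tfrac3{16}n^3\varepsilon^6+o(\varepsilon^6),\qquad \omega_2+\tfrac3{16}n^3\varepsilon^6+o(\varepsilon^6).$$
By (\ref{lead}) this matrix has an eigenbasis of bounded condition number. Its eigenvalues are at least a constant times $\varepsilon^6$ apart. So this error and the one from Step 1 move each multiplier by $o(\varepsilon^6)$. Multiplying the frequencies by $T_*$ proves the lemma. \hfill$\square$

\subsection{Invariant tori}

We now bring the two ends of the path together.

\begin{prop}\label{indep}
For all large $r_0$ outside a discrete set, the six multipliers $e^{\pm i\gamma_j}$ of $c(r_0)$ are distinct and lie on the unit circle. The functions $1,\gamma_1(r),\gamma_2(r),\gamma_3(r)$ are linearly independent on every neighbourhood of $r_0$.
\end{prop}
\textbf{Proof: } Compose the time-$2T$ map of (\ref{ham}) with the rotation by $-2\psi$, and linearize at the initial point of $c(r)$. The infinitesimal rotations contribute the eigenvalues $1,e^{\pm2i\psi}$. The flow direction, the energy and $L$ contribute the eigenvalue $1$ three more times. So the characteristic polynomial is
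$$(z-1)^4\,(z^2-2z\cos2\psi+1)\prod_{j=1}^3(z^2-2\tau_jz+1),\qquad \tau_j=\cos\gamma_j.$$
The reflection in the plane of motion splits off a real $4\times4$ block of normal variations. It contains $e^{\pm2i\psi}$ and one further pair, say the third. Hence $\tau_1+\tau_2$, $\tau_1\tau_2$ and $\tau_3$ are real analytic functions of $r\in\mathbb{R}$.

As $r\to\infty$ the matrix converges to the monodromy of the frozen planet. By Lemmas~\ref{radial} and~\ref{bend}
$$\{\tau_1,\tau_2\}\to\{\cos\gamma_{\rm r},\cos\gamma_{\rm b}\},\qquad \tau_3\to\cos\gamma_{\rm b}.$$
Because $\cos\gamma_{\rm r}\ne\cos\gamma_{\rm b}$, all $\tau_j$ are real and lie in $(-1,1)$ for large $r$.

The cubic polynomial with roots $\tau_j$ extends holomorphically to a connected neighbourhood of $\mathbb{R}$ in $\mathbb{C}$. Consider the points at which it has a multiple root or a root $\pm1$. By Lemma~\ref{asym} they form a discrete set. Its complement is connected, and the $\gamma_j$ can be continued along every path in it. So a nontrivial linear relation near $r_0$ would continue to the arc of Lemma~\ref{arc}. On the way the $\gamma_j$ can only be permuted, change sign, and be shifted by multiples of $2\pi$. The relation would remain nontrivial, contradicting Lemma~\ref{asym}. \hfill$\square$

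\medskip
We need the following form of the KAM theorem.

\begin{thm}[R\"ussmann \cite{ru}, see also \cite{se}]\label{kam}
Let $h$ be real analytic near a closed ball $\mathcal{B}\subset\mathbb{R}^n$, and assume that $\nabla h(\mathcal{B})$ lies in no hyperplane through the origin. Fix a complex neighbourhood of $\mathcal{B}\times\mathbb{T}^n$. Then every real analytic Hamiltonian sufficiently close to $h$ on this neighbourhood has a set of positive measure consisting of analytic invariant Lagrangian tori with Diophantine linear flow.
\end{thm}

\noindent\textbf{Proof of Theorem~\ref{main}: } Choose $r_0$ as in Proposition~\ref{indep}. By Lemma~\ref{bounds} we can rescale $c(r_0)$ to energy $E$. If $r_0$ is large, this orbit and all its rotations lie in the interior of the given neighbourhood of $\mathcal{F}_E$.

None of the multipliers is $1$. So the orbit belongs to a locally unique analytic family of periodic orbits of $H_L$ of energy $E$, parametrized by $L$. This family contains the rescaled orbits $c(r)$ for $r$ near $r_0$. Hence $1,\gamma_1,\gamma_2,\gamma_3$ are also linearly independent as functions of $L$.

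By Floquet theory there are analytic symplectic coordinates $(\vartheta_0,J,w)\in\mathbb{T}\times\mathbb{R}\times\mathbb{C}^3$ near these orbits, depending analytically on $L$, in which
$$H_L=E+\omega_0J+\frac12\sum_{j=1}^3\omega_j|w_j|^2+O\big(J^2+|J||w|+|w|^3\big).$$
Here $\omega_0=\pi/T$ and $2T\omega_j\equiv\pm\gamma_j$ modulo $2\pi$. So the four components of $\omega(L)$ are linearly independent functions. Put $J=\eta^2I_0$ and $w_j=\eta\sqrt{2I_j}\,e^{i\vartheta_j}$, with $I\in(1,2)^4$. The motion is then governed by
$$\eta^{-2}(H_L-E)=\omega(L)\cdot I+O(\eta).$$

We regard $L$ as a fifth action, conjugate to an auxiliary angle. The unperturbed frequency map is $(\omega(L),\omega'(L)\cdot I)$. Suppose that $a\cdot\omega+a_4\,\omega'\cdot I\equiv0$. Differentiating in $I$ gives $a_4=0$, and then $a=0$. Hence Theorem~\ref{kam} applies for small $\eta$.

The first integral $L$ is constant on each of the resulting tori. Being Lagrangian, such a torus is invariant under rotation of the auxiliary angle. Its quotient is a four-dimensional Diophantine invariant torus of $H_L$. These tori fill a set of positive measure in the variables $(L,R,P,q,p)$, that is, in the quotient of the phase space by $SO(3)$. Their preimage therefore has positive measure. If we fix the vector $\Pi$, the preimage of a torus is $\mathbb{T}^4\times S^1$. The derivative of the last angle is an analytic function on $\mathbb{T}^4$. By the Diophantine condition the flow on this five-dimensional torus is conjugate to a linear one.

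Finally we rescale each torus to energy $E$. By Fubini's theorem we obtain a set of positive measure in $\Sigma_E$. For small $\eta$ it is as close as we like to the rotations of the orbit chosen at the beginning. So it lies in the given neighbourhood and contains no collisions. \hfill$\square$

\appendix

\section{Long-lived quantum states}\label{quantum}

Let $\hat H$ be the Schr\"odinger operator obtained from (\ref{ham}) by replacing $p_j$ with $-i\nabla_{q_j}$. The rotating frozen planets give rise to approximate eigenfunctions of $\hat H$ whose energies approach the double ionization threshold.

\begin{prop}\label{quasi}
Let $\mathcal{W}\subset\mathbb{R}^6$ be a neighbourhood of the projection of $\mathcal{F}_{-1}$ to configuration space. There are $L_0>0$, energies $E_j\sim-L_0^2/j^2$, and smooth functions $\Psi_j$ of $L^2$-norm one with compact support in $|E_j|^{-1}\mathcal{W}$, such that
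$$\|(\hat H-E_j)\Psi_j\|=O(j^{-k})\qquad\text{for every }k.$$
\end{prop}

It follows that $\|e^{-it\hat H}\Psi_j-e^{-itE_j}\Psi_j\|\le C_k|t|j^{-k}$. So these states survive longer than any power of $j$, whereas the classical period is of order $j^3$. For small $\mathcal{W}$ we have $|q_2|<|q_1|$ on the support, so the same estimate holds after symmetrizing or antisymmetrizing. We do not claim that $\hat H$ has a resonance near each $E_j$.

We use the Gaussian beam construction of Babich--Lazutkin and Ralston \cite{ra}, in the semiclassical form of \cite{ch}. Let $P_h$ be a formally self-adjoint elliptic semiclassical differential operator. Suppose that its principal symbol has a closed orbit of energy $E$ whose nontrivial multipliers are $e^{\pm i\alpha_1},\dots,e^{\pm i\alpha_n}$, with $\pi,\alpha_1,\dots,\alpha_n$ real and rationally independent. Then as $h\to0$ there are real numbers $z_h\to E$ and functions $u_h$ of norm one, microlocalized on the orbit, with $(P_h-z_h)u_h=O(h^\infty)$.

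\medskip\noindent
\textbf{Proof of Proposition~\ref{quasi}: } Take the family from the proof of Theorem~\ref{main} with $E=-1$, so close to $\mathcal{F}_{-1}$ that all its rotations project into the interior of $\mathcal{W}$. By analyticity and linear independence, $\pi,\gamma_1,\gamma_2,\gamma_3$ are rationally independent for all but countably many $L$. Fix such a value $L_0$ and put $h=L_0/j$. Dilation by $h^2$ transforms $\hat H$ into $h^2\hat H_h$, where $\hat H_h$ is the quantization of (\ref{ham}) with Planck constant $h$.

Let $\hat\Pi$ be the semiclassical angular momentum, and put $\Lambda=\hat\Pi_x^2+\hat\Pi_y^2$. For $b>0$ restrict $\hat H_h+b\Lambda$ to the functions with $\hat\Pi_z=hj=L_0$. Near the orbit we can separate the azimuth of the outer electron. This leaves an elliptic semiclassical operator in five variables. Its symbol is the reduction of $H+b(\Pi_x^2+\Pi_y^2)$ at $\Pi_z=L_0$, and the rotating frozen planet is a closed orbit of it.

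The added term generates rotations, so it does not change the $\gamma_j$. It turns $(\Pi_x,\Pi_y)$ with angular velocity $-2bL_0$. The remaining multipliers are therefore $e^{\pm i(2\psi+4bL_0T)}$. For all but countably many $b$ the nonresonance condition holds. We obtain functions $\Psi$ of norm one with
$$\|(\hat H_h+b\Lambda-z_h)\Psi\|=O(h^\infty),\qquad z_h\to-1,$$
and we may cut them off to a small neighbourhood of the rotated orbits. Since the symbol of $\Lambda$ vanishes on the orbit, $\|\Lambda\Psi\|\to0$.

Decompose $\Psi$ according to the total angular momentum. The components are orthogonal eigenfunctions of $\Lambda$, and $\hat H_h$ respects the decomposition. They are obtained by averaging over $SO(3)$, so they are smooth and supported in a fixed compact subset of the interior of $\mathcal{W}$. By Markov's inequality one of them has eigenvalue $\mu\le2\|\Lambda\Psi\|$ and, after normalization, at most twice the error of $\Psi$. Undoing the dilation gives $\Psi_j$, with $E_j=h^2(z_h-b\mu)$. \hfill$\square$

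\end{document}
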